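\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Cok}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Endol}{endol}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\md}{\hbox{-}\mathrm{mod}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\ZZ}{\mathbb{Z}}

\title{\bf\Large A tame--wild dichotomy for the Auslander--Reiten translate}
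\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that a finite-dimensional algebra over an algebraically closed field is tame if and only if $\dim\tau M/\dim M$ tends to $1$ as the dimension of the indecomposable module $M$ tends to infinity. Brenner's conjecture follows: over a tame algebra, the middle term of an almost split sequence has at most five indecomposable summands. We also deduce that the regular components of a tame algebra are tubes or of type $\ZZ A_\infty$, $\ZZ A_\infty^\infty$ or $\ZZ D_\infty$, and that tame self-injective algebras have complexity at most two. For algebras without loops we obtain a sharper criterion for tameness, which rules out $\ZZ A_\infty$.
\end{abstract}

\section{Introduction}

Throughout, \emph{$\Lambda$ is a finite-dimensional algebra over an algebraically closed field $k$}, except in (\ref{C:perfect}), where $k$ is only assumed to be perfect. Modules are finite-dimensional left modules, and $\Lambda\md$ is their category. We write $|M|=\dim_kM$ and $\ell=|\Lambda|$. The Auslander--Reiten translate is $\tau=D\Tr$, where the transpose is computed from a minimal projective presentation.

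\begin{definition}\label{D:tame}
A \emph{representation embedding} is an exact $k$-linear functor between module categories which sends indecomposables to indecomposables and non-isomorphic modules to non-isomorphic modules.

The algebra $\Lambda$ is \emph{wild} iff some $\Lambda$-$k\langle x,y\rangle$-bimodule $Z$, free of finite rank on the right, gives a representation embedding $Z\otimes-:k\langle x,y\rangle\md\to\Lambda\md$. It is \emph{tame} iff, for each $n$, there are finitely many $\Lambda$-$k[x]$-bimodules $Z_i$, free of rank $n$ on the right, such that almost all indecomposables of dimension $n$ are isomorphic to some $Z_i\otimes_{k[x]}k[x]/(x-\alpha)$.
\end{definition}

By Drozd's theorem \cite{D}, \cite{CB}, every algebra is tame or wild, and not both. Crawley-Boevey proved in \cite[Theorem D]{CB} that, over a tame algebra, almost all indecomposables of each dimension satisfy $\tau M\cong M$. That theorem gives no information on the finitely many exceptions in each dimension, and the exceptions fill every Auslander--Reiten component other than the homogeneous tubes. Our main result covers all indecomposables.

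\begin{theorem}\label{T:main}
The following holds for any finite-dimensional algebra $\Lambda$.
\begin{enumerate}
\item If $\Lambda$ is tame, then every indecomposable $\Lambda$-module $M$ satisfies
$$\Big|\sqrt{\dim_k\tau M}-\sqrt{\dim_k M}\,\Big|\leq 3\dim_k\Lambda.$$
\item If $\Lambda$ is wild, then there are a real number $\gamma>1$ and integers $n_1<n_2<\cdots$ such that, for each $i$, infinitely many non-isomorphic indecomposables $M$ satisfy $\dim_kM=n_i$ and $\dim_k\tau M\geq\gamma n_i$.
\end{enumerate}
Thus, $\Lambda$ is tame iff $\dim_k\tau M/\dim_kM\to1$ as $\dim_kM\to\infty$, with $M$ indecomposable.
\end{theorem}

The first application is the conjecture of S. Brenner on almost split sequences, see \cite{BrB}, \cite{PT}, \cite{MPS}.

\begin{theorem}\label{T:brenner}
Let $\Lambda$ be tame and let $0\to X\to Y_1\oplus\cdots\oplus Y_s\to Z\to0$ be an almost split sequence, with all $Y_i$ indecomposable. Then $s\leq5$. If $s=5$, one of the $Y_i$ is projective and injective.
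\end{theorem}

A component of the Auslander--Reiten quiver is \emph{regular} iff it contains no projective and no injective module. All but finitely many components are regular.

\begin{theorem}\label{T:components}
Every regular component of a tame algebra is a stable tube or has one of the forms $\ZZ A_\infty$, $\ZZ A_\infty^\infty$, $\ZZ D_\infty$.
\end{theorem}

\begin{theorem}\label{T:complexity}
Every module $M$ over a tame self-injective algebra has complexity at most two, that is, $\dim_k\Omega^nM=O(n)$.
\end{theorem}

At a simple module without self-extensions, we can prove a bound by an absolute constant.

\begin{theorem}\label{T:four}
Let $\Lambda$ be tame and let $S$ be a simple module with $\Ext^1_\Lambda(S,S)=0$. Then, for every indecomposable $M$,
$$\big|\dim_k\Ext^1_\Lambda(S,M)-\dim_k\Hom_\Lambda(M,S)\big|\leq4.$$
That is, the multiplicities of $S$ in the tops of $\tau^{-1}M$ and $M$ differ by at most $4$.
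\end{theorem}

\begin{theorem}\label{T:noloops}
Assume that $\Ext^1_\Lambda(S,S)=0$ for all simple modules $S$. Then $\Lambda$ is tame iff the inequality of (\ref{T:four}) holds for all simple $S$ and all indecomposable $M$. In this case, $\Lambda$ has no component of the form $\ZZ A_\infty$.
\end{theorem}

The last theorem applies to all algebras of finite global dimension, see \cite{Ig}. We do not know whether $\ZZ A_\infty$ can occur for a tame algebra with loops, nor whether $\dim_k\tau M-\dim_kM$ is bounded on the indecomposables of every tame algebra.

This note was prompted by the work of Bautista, P\'erez and Salmer\'on \cite{BPS}. Following Bongartz \cite{Bo}, they show that infinite type forces a representation embedding from a principal ideal domain, and hence infinite families of indecomposables in infinitely many endolengths. We look for conditions which force an embedding from $k\langle x,y\rangle$. By our results, a single $\tau$-orbit of faster than quadratic growth, or a single almost split sequence with six middle terms, is enough. In the other direction, (\ref{T:main})(2) is a statement of the second Brauer--Thrall type for wild algebras. It implies the converse of Crawley-Boevey's theorem, which we do not claim as new: see Zhang and Xu \cite{ZX} and the recent work of Chen, Chen, Wen and Xia \cite{CCWX}.

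The model for (\ref{T:brenner}) is the theorem of Bautista and Brenner \cite{BB} that $s\leq4$ in finite type, which was extended by Liu \cite{L}. Brenner's conjecture was proved for special classes of algebras in \cite{PT} and \cite{MPS}, and our deduction of it from (\ref{T:main}) uses length estimates of the kind found in \cite{BB} and \cite{L}. Theorem (\ref{T:components}) is the analogue for tame algebras of Webb's theorem \cite{W} for group algebras; for the general problem on shapes of components, see \cite{Rin}. Theorem (\ref{T:complexity}) was stated by Rickard \cite{Ric}, but his proof has a gap. Farnsteiner \cite{F} recovered it for finite group schemes, using support varieties.

Unlike \cite{BPS}, we use no reduction of matrix problems beyond the statements of Drozd and Crawley-Boevey quoted above. We count the parameters of modules equipped with an endomorphism. This device, and the computation with Jordan types in \S\ref{S:simple}, go back to Kac \cite{K}. The description of tameness by numbers of parameters is well known, see \cite{P}.

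\section{Strategy for the proof of theorem (\ref{T:main})}

Let $A=\Lambda[t]$ be the polynomial algebra in a central variable. An $A$-module is a $\Lambda$-module $N$ together with an endomorphism $t_N$. The symbols $\tau N$ and $\Tr N$ always refer to the underlying $\Lambda$-module. We denote by $\rep_A(n)$ and $\rep_\Lambda(n)$ the varieties of module structures on $k^n$, with their usual $\GL_n$-actions. The subsets and the numerical invariants considered below are constructible, by Chevalley's theorem.

\begin{definition}
A \emph{family} of $n$-dimensional $A$-modules is a non-empty constructible $\GL_n$-stable subset $\X\subseteq\rep_A(n)$. Its \emph{excess} is
$$\ex(\X)=\dim\X-n^2.$$
We put $p(n)=\dim\rep_A(n)-n^2$. Thus $p(0)=0$, and $p(n)=-\infty$ if there is no module of dimension $n$.
\end{definition}

We shall see that $p$ grows at most linearly in the tame case and quadratically in the wild case. In \S\ref{S:quot}, we estimate the change in the excess when we factor out the $A$-submodules generated by $c$ elements. The term of this estimate which is linear in $c$ is $c(|N|-|\tau N|)$. The two parts of (\ref{T:main}) come from applying the estimate to the families constructed in (\ref{L:radical}) and (\ref{L:critical}), respectively.

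\begin{lemma}\label{L:parameters}
The following holds.
\begin{enumerate}
\item If every member of a family $\X$ is isomorphic, as a $\Lambda$-module, to a point of the constructible set $C\subseteq\rep_\Lambda(n)$, then $\ex(\X)\leq\dim C$.
\item If $\Lambda$ is tame, then $p(n)\leq n$ for all $n$.
\item If $\Lambda$ is wild and the bimodule $Z$ of (\ref{D:tame}) has rank $\rho$, then $p(\rho s)\geq s^2$ for all $s\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For each $u$, the pairs $(M,f)$ with $M\in C$, $|\End_\Lambda(M)|=u$ and $f\in\End_\Lambda(M)$ form a set $C_u\subseteq\rep_A(n)$ of dimension at most $\dim C+u$. The non-empty fibres of the action map $\GL_n\times C_u\to\rep_A(n)$ have dimension at least $u$, since $(g,M,f)$ and $(gh^{-1},M,hfh^{-1})$ have the same image for $h\in\Aut_\Lambda(M)$. So each image has dimension at most $n^2+\dim C$, and finitely many of these images cover $\X$.

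(2) Forming direct sums, we see that all $n$-dimensional modules occur, up to isomorphism, in the images of finitely many morphisms $k^s\to\rep_\Lambda(n)$ with $s\leq n$. Now apply (1).

(3) Put $n=\rho s$. The bimodule $Z$ gives a morphism $\phi:M_s(k)^2\to\rep_\Lambda(n)$. On a dense open set $O$, the number $u=|\End_\Lambda(\phi(x))|$ is constant. The triples $(g,x,f)$ with $g\in\GL_n$, $x\in O$ and $f\in\End_\Lambda(\phi(x))$ form a variety of dimension $n^2+2s^2+u$. Send such a triple to $g\cdot(\phi(x),f)\in\rep_A(n)$. Within a fibre, $x$ stays in one $\GL_s$-orbit; given $x$, the element $g$ stays in one coset of $\Aut_\Lambda(\phi(x))$; and $g$ determines $f$. Hence the fibres have dimension at most $s^2+u$, and the image has dimension at least $n^2+s^2$.
\end{proof}

\begin{lemma}\label{L:radical}
Let $M$ be an indecomposable $\Lambda$-module, $J=\rad\End_\Lambda(M)$, and $a\geq1$. Let $O$ be a dense open subset of $M_a(J)\subseteq\End_\Lambda(M^a)$. Then the $A$-modules isomorphic to $(M^a,\psi)$, for some $\psi\in O$, form a family of excess at least $-a^2$.
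\end{lemma}

\begin{proof}
With $n=a|M|$, this family is the image of $\GL_n\times O$, which has dimension $n^2+a^2|J|$. The fibres have dimension at most $\dim\Aut_\Lambda(M^a)=a^2(|J|+1)$.
\end{proof}

\begin{lemma}\label{L:critical}
Let $\Lambda$ be wild, with $\rho$ as in (\ref{L:parameters}), and let $h\geq1$ be an integer. There is a least $n$ with $p(n)>hn$, and it satisfies $1\leq n\leq2h\rho^2$. The $n$-dimensional $A$-modules which are indecomposable over $\Lambda$, and on which $t$ is nilpotent, form a family $\X$ with $\ex(\X)\geq hn$. Moreover, $n\to\infty$ as $h\to\infty$.
\end{lemma}

\begin{proof}
For $s=h\rho+1$ we have $p(\rho s)\geq s^2>h\rho s$. So $n$ exists and $1\leq n\leq\rho s\leq2h\rho^2$. A fixed $n$ satisfies $p(n)>hn$ for only finitely many $h$, which gives the last assertion.

Let $\mathcal D\subseteq\rep_A(n)$ be the open set where $t$ has at least two eigenvalues. Its points are decomposable $A$-modules. So it is covered by the images of the direct sum maps
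$$\GL_n\times\rep_A(n')\times\rep_A(n'')\longrightarrow\rep_A(n),$$
where $n'+n''=n$ and $n',n''\geq1$. The non-empty fibres have dimension at least $n'^2+n''^2$. By the minimality of $n$, we get $\dim\overline{\mathcal D}\leq n^2+hn$.

Suppose that $(N,f)\in\rep_A(n)$ and that $\End_\Lambda(N)$ has an idempotent $e\neq0,1$. Then $e+\beta f$ has at least two eigenvalues for almost all $\beta\in k$. So $(N,f+\alpha e)\in\mathcal D$ for almost all $\alpha\in k$, and $(N,f)\in\overline{\mathcal D}$.

Therefore the complement of $\overline{\mathcal D}$ consists of modules which are indecomposable over $\Lambda$, and it has dimension at least $n^2+hn+1$. Each of its points is obtained from a point of $\X$ by adding a scalar to the action of $t$. Hence $\dim\X\geq n^2+hn$.
\end{proof}

\section{Quotients and the transpose}\label{S:quot}

Given $A$-modules $L$ and $Y$, let $\mathcal Z(Y,L)$ be the vector space of block upper triangular $A$-module structures on $L\oplus Y$ with diagonal blocks $L$ and $Y$. Let $\Delta$ be the operator $\xi\mapsto t_L\xi-\xi t_Y$ on $\Ext^1_\Lambda(Y,L)$, and put $\kappa(Y,L)=|\Ker\Delta|$.

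\begin{lemma}\label{L:cocycles}
We have $\dim\mathcal Z(Y,L)=|Y||L|+\kappa(Y,L)$.
\end{lemma}

\begin{proof}
For $u\in\Hom_k(Y,L)$, let $\partial u$ be the inner derivation $b\mapsto bu-ub$ from $\Lambda$ to $\Hom_k(Y,L)$. A point of $\mathcal Z(Y,L)$ is given by its upper right blocks. These are a derivation $z:\Lambda\to\Hom_k(Y,L)$ and a map $u\in\Hom_k(Y,L)$, subject to the condition $t_Lz-zt_Y=\partial u$, which says that $t$ commutes with $\Lambda$.

A derivation $z$ occurs iff its class lies in $\Ker\Delta$. Such derivations form a space of dimension $\kappa(Y,L)+\operatorname{rank}\partial$. For each of them, $u$ runs through a coset of $\Ker\partial$. Finally, $\operatorname{rank}\partial+|\Ker\partial|=|Y||L|$.
\end{proof}

The point of the next bound is that it depends on the number of generators of $L$ over $A$, and not on its dimension.

\begin{lemma}\label{L:kappa}
If $L$ is a quotient of the $A$-module $F=(A/t^rA)^c$, then $\kappa(Y,L)\leq c\,|\tau Y|$ for every $A$-module $Y$.
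\end{lemma}

\begin{proof}
The kernel and the cokernel of an operator on a finite-dimensional space have the same dimension. Hence this dimension does not increase when we pass to a stable subspace, or to the quotient by one.

Take a minimal projective presentation $P_1\xrightarrow{g}P_0\to Y\to0$ over $\Lambda$, and lift $t_Y$ to endomorphisms $\theta_i$ of $P_i$ with $g\theta_1=\theta_0g$. For an $A$-module $W$, put
$$E(W)=\Cok\big(\Hom_\Lambda(P_0,W)\to\Hom_\Lambda(P_1,W)\big),$$
with the operator induced by $f\mapsto t_Wf-f\theta_1$. Then $\Ext^1_\Lambda(Y,L)$, with its operator $\Delta$, is a stable subspace of $E(L)$. As $P_1$ is projective, $E(L)$ is a quotient of $E(F)$, compatibly with the operators.

Now $E(F)=\Tr Y\otimes_k(k[t]/t^r)^c$, and its operator has the form $1\otimes t-\theta\otimes1$, for a linear endomorphism $\theta$ of $\Tr Y$. Its cokernel is spanned by the image of $\Tr Y\otimes_kk^c$. So it has dimension at most $c|\Tr Y|=c|\tau Y|$.
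\end{proof}

\begin{proposition}\label{P:key}
Let $\X$ be a family of $n$-dimensional $A$-modules such that $t^rN=0$ and $|\tau N|\leq m$ for all $N\in\X$. Then, for each $c\geq1$, there is an integer $d\in[0,n]$ with
$$p(n-d)\geq\ex(\X)+c(n-m)-2rc^2\ell^2.$$
If $t^{r-1}N\neq0$ for all $N\in\X$, we can take $d\geq r$.
\end{proposition}

\begin{proof}
Consider the pairs $(N,v)$ with $N\in\X$ and $v=(v_1,\ldots,v_c)\in(k^n)^c$. Under the last hypothesis, we also require $t^{r-1}v_1\neq0$. In both cases, these pairs form a set of dimension $\dim\X+nc$. Partition it according to the dimension $d$ of the submodule $\sum_iAv_i$, and choose a part of full dimension. If $t^{r-1}v_1\neq0$, then $d\geq r$.

The chosen part is $\GL_n\cdot T$, where $T$ consists of the pairs with $\sum_iAv_i=k^d\oplus0$. Since $T$ is stable under the stabilizer of this subspace, we have
\begin{equation}\label{E:T}
\dim\X+nc\leq d(n-d)+\dim T.
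\end{equation}
A point $(N,v)$ of $T$ determines the submodule $L=k^d\oplus0$ with its generators $v$, the quotient $Y=N/L\in\rep_A(n-d)$, and an element of $\mathcal Z(Y,L)$. It is determined by these data, whose parameters we bound in turn.

\medskip\noindent\emph{The submodule.}
Let $F=(A/t^rA)^c$, so that $d\leq|F|=rc\ell$. The pair $(L,v)$ is determined, up to the action of $\GL_d$, by the kernel $K$ of the surjection $F\to L$ given by $v$. The tangent space at $K$ of the scheme of $t$-stable subspaces of $F$ is $\Hom_{k[t]}(K,F/K)$. As $F$ is generated by $c\ell$ elements over the principal ideal domain $k[t]$, so is $K$. Thus the tangent space has dimension at most $c\ell d$. The pairs $(L,v)$ therefore form a set of dimension at most $d^2+rc^2\ell^2$.

\medskip\noindent\emph{The quotient.}
The modules $Y$ form a set of dimension at most $(n-d)^2+p(n-d)$.

\medskip\noindent\emph{The extension.}
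Let $P_1\to P_0$ be a minimal projective presentation of $N$ over $\Lambda$. As $F$ is free over $\Lambda$, lifting $F\to N$ to $P_0$ gives a projective presentation $P_1\oplus F\to P_0$ of $Y$. After applying $\Hom_\Lambda(-,\Lambda)$, its cokernel has dimension at most $|\Tr N|+|F|$ and has $\Tr Y$ as a direct summand. So $|\tau Y|\leq m+rc\ell$. From (\ref{L:cocycles}) and (\ref{L:kappa}), we obtain
$$\dim\mathcal Z(Y,L)\leq d(n-d)+cm+rc^2\ell.$$

Adding the three bounds and using (\ref{E:T}), we get
$$\dim\X+nc\leq n^2+p(n-d)+cm+rc^2(\ell^2+\ell),$$
and the statement follows.
\end{proof}

\section{The dichotomy}

For an indecomposable $\Lambda$-module $M$, let $r(M)$ be the least $r\geq1$ such that $(\rad\End_\Lambda(M))^r=0$. Clearly $r(M)\leq|M|$.

\begin{proposition}\label{P:tame}
Let $\Lambda$ be tame and let $M$ be indecomposable. Then
$$|M|-|\tau M|\leq3\ell\sqrt{r(M)}.$$
If $M$ is not projective, we also have $|\tau M|-|M|\leq3\ell\sqrt{r(\tau M)}$.
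\end{proposition}

\begin{proof}
Put $r=r(M)$ and $\delta=|M|-|\tau M|$. The members of the family in (\ref{L:radical}) are annihilated by $t^r$. Apply (\ref{P:key}) to it, with $n=a|M|$ and $m=a|\tau M|$. Together with (\ref{L:parameters})(2), this gives
$$-a^2+ac\delta-2rc^2\ell^2\leq a|M|\qquad\hbox{for all }a,c\geq1.$$
Replace $(a,c)$ by $(sa,sc)$, divide by $s^2$, and let $s\to\infty$. We get $\delta\leq x+2r\ell^2/x$ for every positive rational $x=a/c$. Hence $\delta\leq2\ell\sqrt{2r}\leq3\ell\sqrt r$.

If $M$ is not projective, apply this inequality to the indecomposable module $\Tr M$ over the tame algebra $\Lambda^{op}$. We have $|\Tr M|=|\tau M|$, $|\tau\Tr M|=|M|$ and $r(\Tr M)=r(\tau M)$, which gives the second inequality.
\end{proof}

\noindent{\bf Proof of Theorem (\ref{T:main}):}
(1) Let $b$ and $b'$ be the larger and the smaller of the numbers $|M|$ and $|\tau M|$. By (\ref{P:tame}), $b-b'\leq3\ell\sqrt b$. Dividing by $\sqrt b+\sqrt{b'}$, we get $\sqrt b-\sqrt{b'}\leq3\ell$.

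(2) Take an integer $h\geq4\ell^2$, and let $n$ and $\X$ be as in (\ref{L:critical}). Passing to a subfamily of the same dimension, we may assume that the nilpotency index $r\geq1$ of $t_N$ and the number $m=|\tau N|$ are constant on $\X$. Apply (\ref{P:key}) with $c=1$. Since $d\geq r$, the minimality of $n$ gives
$$h(n-r)\geq p(n-d)\geq hn+n-m-2r\ell^2.$$
Therefore,
$$m-n\geq r(h-2\ell^2)\geq\frac h2\geq\frac n{4\rho^2}.$$
The members of $\X$ are indecomposable over $\Lambda$. As $\ex(\X)>0$, they represent infinitely many isoclasses of $\Lambda$-modules, by (\ref{L:parameters})(1). Since $n\to\infty$ as $h\to\infty$, the statement holds with $\gamma=1+1/(4\rho^2)$.

The last assertion follows from (1), (2) and Drozd's theorem. \hfill$\square$

\medskip
Iterating (\ref{T:main})(1), we obtain the following.

\begin{corollary}\label{C:growth}
If $\Lambda$ is tame and $M$ is indecomposable, then
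$$|\tau^{\pm n}M|\leq\big(\sqrt{|M|}+3\ell n\big)^2\qquad\hbox{for all }n\geq0.$$
\end{corollary}

\noindent{\bf Proof of Theorem (\ref{T:complexity}):}
Let $N$ be indecomposable and not projective. Every map from $N$ to a projective module has its image in the radical. So an endomorphism of $N$ which factors through a projective maps $N$ into $\rad N$, and a product of $\ell$ such endomorphisms is zero. It follows that $r(N)\leq\ell\,|\underline{\End}_\Lambda(N)|$.

We may assume that $M$ is indecomposable and not projective. As $\Lambda$ is self-injective, $\tau$ is an autoequivalence of the stable category. Hence $r(\tau^nM)$ is bounded independently of $n$, and (\ref{P:tame}) gives $|\tau^nM|=O(n)$. Now $\tau^nM\cong\nu^n\Omega^{2n}M$, where the Nakayama functor $\nu$ is an autoequivalence of $\Lambda\md$ and so preserves length, see \cite[IV.3]{ARS}. Thus $|\Omega^{2n}M|=O(n)$. Finally, $|\Omega^{2n+1}M|\leq\ell|\Omega^{2n}M|$. \hfill$\square$

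\medskip
In the setting of \cite{BPS}, our bound holds for the \emph{endolength} $\Endol(M)$, the length of $M$ over its endomorphism algebra.

\begin{corollary}\label{C:perfect}
Let $k$ be a perfect field and assume that $\Lambda\otimes_k\overline k$ is tame. Then every indecomposable $\Lambda$-module $M$ satisfies
$$\Big|\sqrt{\Endol(\tau M)}-\sqrt{\Endol(M)}\,\Big|\leq3\dim_k\Lambda.$$
\end{corollary}

\begin{proof}
This is clear if $M$ is projective. Otherwise, the endomorphism algebras of $M$ and $\tau M$ have the same residue division algebra $E$. By \cite[(4.3)]{BPS}, the two endolengths are $|M|/|E|$ and $|\tau M|/|E|$.

Since $k$ is perfect, $E\otimes_k\overline k\cong M_m(\overline k)^s$ for some $m$ and $s$. Then $M\otimes_k\overline k\cong(M_1\oplus\cdots\oplus M_s)^m$, where the $M_i$ are indecomposable and Galois conjugate. The translate commutes with extension of scalars and with Galois conjugation. So the two endolengths are $(\dim_{\overline k}M_1)/m$ and $(\dim_{\overline k}\tau M_1)/m$, and we can apply (\ref{T:main})(1) to $M_1$.
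\end{proof}

\section{Almost split sequences and regular components}

In this section, tameness is used only through (\ref{C:growth}). For the basic properties of irreducible morphisms, see \cite[Chapters V and VII]{ARS}.

\begin{lemma}\label{L:five}
Let $0\to X\to Y_1\oplus\cdots\oplus Y_5\oplus Y'\to Z\to0$ be an almost split sequence, where $Y_1,\ldots,Y_5$ are indecomposable and not injective. Assume that
\begin{equation}\label{E:five}
\sum_{i=1}^5\min(|Y_i|,|Z|)\leq2|Z|,
\end{equation}
which holds whenever $|X|\leq|Z|$. Then $|\tau^{-n}Z|\geq2^n|Z|$ for all $n\geq0$. In particular, $\Lambda$ is not tame.
\end{lemma}

\begin{proof}
The module $Z$ is a summand of the middle term of the almost split sequence starting at $Y_i$. Hence $|\tau^{-1}Y_i|\geq|Z|-\min(|Y_i|,|Z|)$. By (\ref{E:five}), the five numbers $|\tau^{-1}Y_i|$ have sum at least $3|Z|$, and any four of them have sum at least $2|Z|$.

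Let $Z\to W$ be minimal left almost split. As $k$ is algebraically closed, there are as many arrows $Z\to\tau^{-1}Y_i$ as arrows $Y_i\to Z$ in the Auslander--Reiten quiver. So $\bigoplus_i\tau^{-1}Y_i$ is a summand of $W$, even if some of the $Y_i$ are isomorphic. Thus $Z\to W$ is not surjective, and $Z$ is not injective. From $|\tau^{-1}Z|=|W|-|Z|$, we get
$$|\tau^{-1}Z|\geq2|Z|\qquad\hbox{and}\qquad|\tau^{-1}Z|>|\tau^{-1}Y_i|\ \hbox{ for all }i.$$
Then the irreducible maps $\tau^{-1}Y_i\to\tau^{-1}Z$ are monomorphisms, so no $\tau^{-1}Y_i$ is injective. The almost split sequence $0\to Z\to W\to\tau^{-1}Z\to0$ therefore satisfies our hypotheses again, and the inequality follows by induction. The last assertion follows from (\ref{C:growth}).
\end{proof}

\noindent{\bf Proof of Theorem (\ref{T:brenner}):}
Suppose that $s\geq5$. Since $\Lambda^{op}$ is tame too, by duality we may assume that $|X|\leq|Z|$. By (\ref{L:five}), at most four of the $Y_i$ are not injective. If $Y_i$ is injective, the irreducible map $Y_i\to Z$ is a proper epimorphism, so $|Y_i|>|Z|$. As $\sum_i|Y_i|=|X|+|Z|\leq2|Z|$, this happens for at most one index.

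Thus $s=5$, and we may assume that $Y_5$ is injective. Then
$$|Y_1|+|Y_2|+|Y_3|+|Y_4|<|X|.$$
An irreducible map into a projective module is a monomorphism, so $Y_1,\ldots,Y_4$ are not projective. If $Y_5$ were not projective either, the dual sequence $0\to DZ\to\bigoplus_iDY_i\to DX\to0$ would satisfy the hypotheses of (\ref{L:five}) over the tame algebra $\Lambda^{op}$. Hence $Y_5$ is projective. \hfill$\square$

\medskip
A function $f$ on the vertices of a regular component is \emph{additive} iff $f(X)+f(\tau X)=\sum f(Y)$ for every vertex $X$, where the sum runs over the arrows $Y\to X$. The dimension is such a function.

\begin{lemma}\label{L:additive}
Every regular component $\mathcal C$ of a tame algebra admits an additive function $f$, with positive real values, such that $f(\tau X)=f(X)$ for all $X\in\mathcal C$.
\end{lemma}

\begin{proof}
For $0<q<1$, the series $f_q(X)=\sum_{n\geq0}q^n|\tau^nX|$ converges by (\ref{C:growth}), and it defines an additive function on $\mathcal C$. As $q\to1$, we have $f_q(X)\to\infty$. Since $f_q(X)=|X|+qf_q(\tau X)$, it follows that $f_q(\tau X)/f_q(X)\to1$.

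Given an arrow $Y\to X$, additivity yields $\limsup f_q(Y)/f_q(X)\leq2$. Similarly, the arrow $\tau X\to Y$ yields $\limsup f_q(X)/f_q(Y)\leq2$. Fix $X_0\in\mathcal C$. As $\mathcal C$ is connected, each ratio $f_q(X)/f_q(X_0)$ stays in a compact subset of $(0,\infty)$ when $q\to1$. Since $\mathcal C$ is countable, all these ratios converge along a suitable sequence $q\to1$. Their limits define $f$.
\end{proof}

\noindent{\bf Proof of Theorem (\ref{T:components}):}
Let $\mathcal C$ be a regular component. By Auslander's theorem \cite[VI.1.4]{ARS}, the dimensions of its modules are unbounded. If $\mathcal C$ contains a $\tau$-periodic module, it is a stable tube, by \cite{HPR}. Otherwise, by \cite{Z}, we have $\mathcal C\cong\ZZ Q$ for a connected locally finite quiver $Q$ without oriented cycles. Let $G$ be the underlying graph of $Q$. From (\ref{L:additive}), we get positive numbers $f_i$, for the vertices $i$ of $G$, such that $2f_i=\sum f_j$, where the sum runs over the edges joining $i$ to a vertex $j$.

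Suppose that $G$ has a Euclidean subgraph $G'$, not necessarily full, and let $w$ be a positive radical vector of $G'$. Then
$$\sum_{i\in G'}w_i\Big(2f_i-\sum_{i-j\ \mathrm{in}\ G'}f_j\Big)=0.$$
All the terms are non-negative, so they vanish. This means that every edge of $G$ at a vertex of $G'$ belongs to $G'$, so $G=G'$.

Let $v_n$ be the vector of the dimensions of the modules in the $n$-th copy of $Q$ in $\ZZ Q$. By additivity, $v_n=\Phi^nv_0$ for a Coxeter transformation $\Phi$ of $G$. This transformation fixes $w$ and has finite order $m$ modulo $\mathbb Qw$, see \cite{DR}. So there is $\alpha\in\mathbb Q$ with $v_{mn}=v_0+n\alpha w$ for all $n\in\ZZ$. Since all these vectors are positive, $\alpha=0$. Then the dimensions in $\mathcal C$ are bounded, a contradiction.

Hence $G$ has no Euclidean subgraph. So it is a finite Dynkin graph or one of $A_\infty$, $A_\infty^\infty$, $D_\infty$. The Cartan matrix of a finite Dynkin graph is invertible, while that of $G$ annihilates $(f_i)$. Only the three infinite graphs remain. \hfill$\square$

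\section{Simple modules without self-extensions}\label{S:simple}

Fix a simple $\Lambda$-module $S$ with $\Ext^1_\Lambda(S,S)=0$. Here we can replace the estimate (\ref{P:key}) by an exact formula.

\begin{remark}\label{R:delta}
For $M\in\Lambda\md$, let $M'$ be the intersection of the kernels of all maps $M\to S$. Since $S$ has no self-extensions, $M'$ is the unique submodule such that $\Hom_\Lambda(M',S)=0$ and $M/M'$ is a direct sum of copies of $S$. Consider the $k$-linear functors
$$U(M)=\Hom_\Lambda(S,M/M')\qquad\hbox{and}\qquad V(M)=\Ext^1_\Lambda(S,M').$$
We have $M/M'\cong S\otimes_kU(M)$ and $|U(M)|=|\Hom_\Lambda(M,S)|$. If $M$ is indecomposable and $M\not\cong S$, every map $S\to M$ has its image in $M'$. So there is an exact sequence $0\to U(M)\to V(M)\to\Ext^1_\Lambda(S,M)\to0$, and
$$\delta_S(M):=|\Ext^1_\Lambda(S,M)|-|\Hom_\Lambda(M,S)|=|V(M)|-2|U(M)|.$$
Since $\tau^{-1}M$ has no non-zero projective summand, no non-zero map $\tau^{-1}M\to S$ factors through a projective. Thus the Auslander--Reiten formula gives $|\Ext^1_\Lambda(S,M)|=|\Hom_\Lambda(\tau^{-1}M,S)|$. This explains the last sentence of (\ref{T:four}).
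\end{remark}

The \emph{type} of a $k[t]$-module on which $t$ is nilpotent is the partition $\mu$ with $\mu_j=|\Ker t^j|-|\Ker t^{j-1}|$. Each partition is the type of exactly one isoclass. The space of homomorphisms between modules of types $\mu$ and $\lambda$ has dimension $\sum_j\mu_j\lambda_j$. If $Y$ is an $A$-module, then $Y'$ is an $A$-submodule, and $U(Y)$ and $V(Y)$ are $k[t]$-modules.

\begin{lemma}\label{L:exact}
Let $\N$ be a family of $A$-modules such that, for all $L\in\N$, we have $\Hom_\Lambda(L,S)=0$ and $\Ext^1_\Lambda(S,L)$ has type $\lambda$. Given a partition $\nu$, let $\N_\nu$ be the family of the $A$-modules $Y$ such that $Y'$ is isomorphic to a member of $\N$ and $U(Y)$ has type $\nu$. Then
$$\ex(\N_\nu)=\ex(\N)+\sum_j\nu_j(\lambda_j-\nu_j).$$
\end{lemma}

\begin{proof}
Let $U_\nu$ be a $k[t]$-module of type $\nu$, and put $W=S\otimes_kU_\nu$ and $w=|W|$. Let $d$ be the dimension of the modules in $\N$. The orbit of $W$ in $\rep_A(w)$ has dimension $w^2-\sum_j\nu_j^2$. For $L\in\N$, we have
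$$\Ext^1_\Lambda(W,L)\cong\Hom_k(U_\nu,\Ext^1_\Lambda(S,L)),$$
and the kernel of $\Delta$ corresponds to the $k[t]$-linear maps. So $\kappa(W,L)=\sum_j\nu_j\lambda_j$.

Let $T$ be the set of block upper triangular $A$-module structures on $k^d\oplus k^w$ whose submodule lies in $\N$ and whose quotient is isomorphic to $W$. By (\ref{L:cocycles}),
$$\dim T=\dim\N+w^2-\sum_j\nu_j^2+dw+\sum_j\nu_j\lambda_j.$$
Let $P\subseteq\GL_{d+w}$ be the stabilizer of $k^d\oplus0$. By the uniqueness of the submodule $Y'$, the map $\GL_{d+w}\times^PT\to\N_\nu$ is bijective. Hence $\dim\N_\nu=dw+\dim T$. Subtracting $(d+w)^2$, we get the formula.
\end{proof}

The next statement is a form of the regularity lemma of \cite{IQS}; for the argument with generic matrices, see also \cite{DM}.

\begin{lemma}\label{L:regularity}
With the notation of (\ref{L:radical}), there is a dense open set $O\subseteq M_a(J)$ such that the types of $U(M^a)$ and $V(M^a)$, with $t$ acting through $\psi$, are the same for all $\psi\in O$, and all their parts are divisible by $a$.
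\end{lemma}

\begin{proof}
Choose a basis $b_1,\ldots,b_s$ of $J$ and write $\psi=\sum_ib_i\otimes T_i$, with $T_i\in M_a(k)$. Then $\psi$ acts on $V(M^a)=V(M)\otimes_kk^a$ as $\sum_iV(b_i)\otimes T_i$. On a dense open set, the ranks of the powers of this operator are those obtained by taking for the $T_i$ generic matrices, over the field $R$ of rational functions in their entries.

By Amitsur's theorem, the $k$-algebra generated by generic matrices is contained in a division subring of $M_a(R)$, see \cite[\S3.2]{Row}. Each power of our operator is a square matrix of size $|V(M)|$ over this division ring. Row and column operations reduce it to a diagonal matrix whose diagonal entries are the identity or the zero element of $M_a(R)$. So its rank over $R$ is divisible by $a$. The parts of the type are differences of such ranks. The same argument applies to $U$.
\end{proof}

\noindent{\bf Proof of Theorem (\ref{T:four}):}
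Since $\delta_S(S)=-1$, we may assume that $M\not\cong S$. Take $a$ even, and let $O$ be as in (\ref{L:regularity}). Denote by $\mu$ and $\lambda$ the types of $U(M^a)$ and $V(M^a)$. Then $\lambda_j-2\mu_j=a\delta_j$ for some integers $\delta_j$, and $\sum_j\delta_j=\delta_S(M)$, by (\ref{R:delta}). In particular, $\sum_j\delta_j^2\geq|\delta_S(M)|$.

Let $\X$ be the family given by (\ref{L:radical}), and let $\N$ be the family of the $A$-modules isomorphic to $Y'$ for some $Y\in\X$. Then $\X\subseteq\N_\mu$, so $\ex(\N_\mu)\geq-a^2$. As $a$ is even, the numbers $\nu_j=\lambda_j/2$ form a partition. By (\ref{L:exact}),
$$\ex(\N_\nu)=\ex(\N_\mu)+\sum_j\Big(\frac{\lambda_j}2-\mu_j\Big)^2\geq a^2\Big(\frac{|\delta_S(M)|}4-1\Big).$$
The members of $\N_\nu$ have dimension $a(|M'|+|S||V(M)|/2)$. By (\ref{L:parameters})(2), this number is an upper bound for $\ex(\N_\nu)$. Letting $a\to\infty$, we get $|\delta_S(M)|\leq4$. \hfill$\square$

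\bigskip
\noindent{\bf Proof of Theorem (\ref{T:noloops}):}
If $\Lambda$ is tame, the inequalities hold by (\ref{T:four}). It remains to prove two claims.

\medskip\noindent\emph{Claim 1: If $\Lambda$ is wild, the numbers $\delta_S(M)$, with $S$ simple and $M$ indecomposable, are unbounded.}
\medskip

Take $h$, $n$ and $\X$ as in (\ref{L:critical}), with $h$ so large that $n>\ell$. Then no member of $\X$ is simple over $\Lambda$. Passing to a subfamily of the same dimension, we may assume that, for some simple $S$, the modules $U(Y)$ and $V(Y)$ have constant types $\mu\neq0$ and $\lambda$ for $Y\in\X$. Define $\N$ as in the previous proof, so that $\ex(\N_\mu)\geq\ex(\X)\geq hn$.

Let $r\geq1$ be the number of non-zero parts of $\mu$, and let $\nu$ be obtained by subtracting $1$ from each of them. The members of $\N_\nu$ have dimension at most $n-r$. By the minimality of $n$ and (\ref{L:exact}),
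$$h(n-r)\geq\ex(\N_\nu)=\ex(\N_\mu)-\sum_{j\leq r}(\lambda_j-2\mu_j+1).$$
Since $\mu_j=0$ for $j>r$, every $Y\in\X$ satisfies
$$\delta_S(Y)\geq\sum_{j\leq r}(\lambda_j-2\mu_j)\geq(h-1)r\geq h-1.$$
As $h$ can be arbitrarily large, the claim follows.

\medskip\noindent\emph{Claim 2: If $\Lambda$ is tame, it has no component of the form $\ZZ A_\infty$.}
\medskip

Suppose that there is one. Label its modules $X_{i,n}$, with $i\in\ZZ$ and $n\geq1$, so that its almost split sequences are
$$0\longrightarrow X_{i,n}\longrightarrow X_{i,n+1}\oplus X_{i+1,n-1}\longrightarrow X_{i+1,n}\longrightarrow0,$$
where $X_{i,0}=0$. There are only finitely many simple modules, so after shifting the first index we may assume that no $X_{i,n}$ with $i\geq0$ is simple.

Let $S$ be any simple module and put $f(X)=|\Hom_\Lambda(X,S)|$. The functor $\Hom_\Lambda(-,S)$ is exact on the sequences above with $i\geq0$. By induction on $n$, we get $f(X_{i,n})=\sum_{j=i}^{i+n-1}f(X_{j,1})$ for $i\geq0$. Therefore, by (\ref{T:four}),
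$$f(X_{n,1})-f(X_{0,1})=f(\tau^{-1}X_{0,n})-f(X_{0,n})=\delta_S(X_{0,n})\leq4.$$
So the modules $X_{n,1}$, with $n\geq0$, have tops of bounded length, and hence bounded dimension. They are pairwise non-isomorphic, and none of them is isomorphic to its translate. This contradicts the theorem of Crawley-Boevey \cite[Theorem D]{CB} recalled in the introduction. \hfill$\square$

\end{document}
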